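\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\definition}{\smallskip\noindent{\it Definition.\quad}}
\newcommand{\tor}{\mathbb T}\newcommand{\IR}{\mathbb R}\newcommand{\IZ}{\mathbb Z}
\newcommand{\IE}{\mathbb E}\newcommand{\IP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\w}{\omega}\newcommand{\ve}{\varepsilon}\newcommand{\vp}{\varphi}\newcommand{\vr}{\varrho}
\DeclareMathOperator{\mes}{mes}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rsp}{sp}

\title[Uniformly rough quasi-periodic potentials]{Positive Lyapunov exponent and localization for quasi-periodic Schr\"odinger equation with uniformly rough potential}
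\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the equation
$$-\vp(n+1)-\vp(n-1)+V(x+n\w)\vp(n)=E\vp(n),\qquad x,\w\in\tor^d,$$
with any number $d$ of frequencies. For each non-integer $s>0$ we describe an explicit open and dense set $\cO^s\subset C^s(\tor^d)$, which contains the Weierstrass function. Let $W\in\cO^s$. For $V=\lambda W$, all large $\lambda$ and most $\w$, we prove that the Lyapunov exponent is $\log\lambda+O(1)$ on the spectrum and positive at all energies, and that Anderson localization holds. For $V=V_0+\delta W$, with $V_0$ any analytic function and $\delta$ small, we prove that for most $\w$ the Lyapunov exponent of $V_0$ survives at all energies up to a small error, and that localization holds wherever that exponent is bounded away from zero. The potential is never varied or randomized.
\end{abstract}
\maketitle

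\section{Introduction}
A continuous function $V:\tor^d\to\IR$ and a pair $(x,\w)\in\tor^d\times\tor^d$ determine the equation
\begin{equation}\label{eq}
-\vp(n+1)-\vp(n-1)+V(x+n\w)\vp(n)=E\vp(n),\qquad n\in\IZ .
\end{equation}
Its monodromy matrices and its Lyapunov exponent are
$$M_{[a,b]}(x,\w,E)=\prod_{n=b}^{a}\begin{pmatrix}V(x+n\w)-E&-1\\1&0\end{pmatrix},$$
$$L(V;\w,E)=\inf_n L_n,\qquad L_n=\frac1n\int_{\tor^d}\log\|M_{[1,n]}(x,\w,E)\|\,dx .$$
We say that \emph{Anderson localization} holds in a Borel set of energies if the spectral measures of \eqref{eq}, restricted to that set, are pure point and the corresponding eigenfunctions decay exponentially.

For non-constant analytic potentials, the Lyapunov exponent is positive at all energies when the coupling is large (Herman [He], Sorets and Spencer [SoSp], Bourgain and Goldstein [BG]), and positivity leads to localization for almost all frequencies [BG]. Klein [Kl1, Kl2] treated Gevrey classes. With finite smoothness, results covering all energies are of two kinds.

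Results of the first kind prescribe the shape of the potential. For $d=1$ these include $C^2$ potentials of cosine type [Si, FSW, WZ, FV] and monotone potentials [JK]. Chulaevsky and Sinai [ChSi] studied non-degenerate smooth potentials with two frequencies.

Results of the second kind choose the potential at random. Chan [Ch] adds to a $C^3$ Morse function on $\tor$ an infinite sequence of small variations, drawn from sets which depend on the coupling, and obtains positivity at all energies for most $\w$. Chulaevsky [Chu] and Chulaevsky and Sodin [ChSo] prove localization for other random ensembles. These theorems do not decide whether any given potential is good.

For a given potential of low regularity and general shape, one has had to discard energies, as in Bjerkl\"ov [Bj] and Chan, Goldstein and Schlag [CGS]. The latter authors propose, in item (4) of their introduction, to remove this exception for generic potentials. There is a real obstacle. For a fixed frequency, an arbitrarily small smooth perturbation can destroy a positive exponent (Wang and You [WY]), and the exponent of a Gevrey potential can be discontinuous in $E$ (Xu and Zhang [XZ]).

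We replace the variations of the potential by a condition on the potential itself. Fix a non-integer $s>0$ and put $q=\lfloor s\rfloor$. The space $C^s(\tor^d)$ consists of the functions whose derivatives of order $q$ are H\"older continuous with exponent $s-q$. Functions on $\tor^d$ are regarded as periodic functions on $\IR^d$. Cubes are parallel to the axes, and vectors of $\IR^d$ are measured in the maximum norm.

\definition A function $W\in C^s(\tor^d)$ is \emph{uniformly rough} if there is $\mu>0$ such that
\begin{equation}\label{rough}
\inf_{\deg p\le q}\ \sup_Q|W-p|\ \ge\ \mu\rho^s\qquad\text{for every cube $Q$ of side }\rho\le1,
\end{equation}
where $p$ runs over polynomials. We denote the set of such functions by $\cO^s$.
\smallskip

The set $\cO^s$ is open and dense in $C^s(\tor^d)$, and it contains the Weierstrass function
$$W_s(x)=\sum_{j\ge0}2^{-js}\cos(2\pi2^jx_1)$$
(Lemma \ref{open}). Our first theorem involves no large parameter.

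\begin{theorem}\label{th1}
Let $V_0$ be real analytic on $\tor^d$, let $W\in\cO^s$, and let $\gamma>0$. There is $\delta_0>0$ such that for every $0<|\delta|<\delta_0$ there is $\Omega\subset\tor^d$, $\mes(\tor^d\setminus\Omega)<\gamma$, with the following properties for all $\w\in\Omega$.
\begin{enumerate}
\item[(a)] $L(V_0+\delta W;\w,E)\ge L(V_0;\w,E)-\gamma$ for all $E\in\IR$.
\item[(b)] For almost every $x$, the potential $V_0+\delta W$ has Anderson localization in $\{E:L(V_0;\w,E)\ge\gamma\}$.
\end{enumerate}
The number $\delta_0$ depends on $W$ only through $\mu$ and a bound for $\|W\|_{C^s}$.
\end{theorem}

Thus (a) and (b) hold on an open subset of $C^s$ which has $V_0$ in its closure. For example, $V_0=2\lambda\sum_i\cos2\pi x_i$ has $L\ge\log\lambda$ by [He]. So for \emph{every} $\lambda>1$, all small $\delta\ne0$ and most $\w$, the potential $V_0+\delta W_s$ has positive exponent at all energies and complete localization.

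\begin{theorem}\label{th2}
Let $V\in\cO^s$. There are $\lambda_0,\beta,C>0$ such that for every $\lambda>\lambda_0$ there is $\Omega\subset\tor^d$, $\mes(\tor^d\setminus\Omega)\le\lambda^{-\beta}$, with the following properties for all $\w\in\Omega$.
\begin{enumerate}
\item[(a)] $L(\lambda V;\w,E)$ is continuous in $E$, it is at least $\log\lambda-C$ for all $E\in\IR$, and
$$\Bigl|L(\lambda V;\w,E)-\int_{\tor^d}\log|\lambda V(x)-E|\,dx\Bigr|\le C(\log\lambda)^{-9}.$$
\item[(b)] For almost every $x$, the potential $\lambda V$ has Anderson localization in $\IR$.
\end{enumerate}
\end{theorem}

If $V$ is any function of class $C^{s'}$ with $s'>s$, then $V+\delta W_s\in\cO^s$ for every $\delta\ne0$. So one explicit function, independent of $\lambda$, does the work of the whole sequence of variations in [Ch]. It does so in any dimension and without a Morse condition. The theorem also applies to $W_s$ itself, which is nowhere differentiable for $s<1$.

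The scope of the method should be noted. A function in $\cO^s$ is nowhere smoother than $C^s$, so we prove nothing about an unperturbed $C^\infty$ Morse potential. We do not know whether the exceptional frequencies, which depend on the potential, can be taken to have measure zero.

Two problems have to be solved. The first is to separate eigenvalues on a finite interval. Write $E_1\le E_2\le\dots$ for the eigenvalues of \eqref{eq} on $[1,N]$ with zero boundary conditions.

\begin{prop}\label{pr3}
Let $V\in\cO^s$ and $A>0$. For large $N$, and for $(x,\w)$ outside a set of measure $N^{-A}$, the following holds for all $a$ and $\kappa$. If one set of $\kappa$ sites carries half of the mass of every eigenvector with eigenvalue within $1/N$ of $E_a$, then
$$E_{a+1}-E_a\ge\exp(-C\kappa\log^2N).$$
\end{prop}

The only randomness here is that $x+i\w$ and $x+j\w$ are independent for $i\ne j$. This prevents the small-scale oscillations of $V$ at different sites from cancelling. At each scale they break a cluster of $m$ eigenvalues with probability at least $cm/\kappa$. It is essential that the resulting exponent is linear in $\kappa$.

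The second problem is to exclude eigenvalues which are nearly constant in $x$. In [Ch] this is done by making the eigenvalues Morse functions. We instead apply the separation estimate to the direct sum of two operators with independent phases. Because the estimate is linear in $\kappa$, it suffices that the resonant sites have density $(\log N)^{-A}$. This follows from equidistribution and from estimates at scale $\log N$.

Several ingredients have precedents. Clusters of eigenvalues are split step by step in the work of Imbrie [Im] and of Dietlein and Elgart [DE] on random operators. Comparing two boxes in order to treat all energies at once goes back to [DK]. The frequency is the source of independence in [BG] and [CGS]. Density of uniformly irregular functions is familiar in multifractal analysis; see [Ja]. The anti-H\"older condition of Chiem [Cm] is a different one, concerning monotone potentials over hyperbolic maps.

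Part I proves the separation estimate. Part II contains the induction on scales and the proofs of the theorems. Standard facts are listed in Appendix B.

\part{}
\section{Uniformly rough potentials}

\begin{lemma}\label{open}
The set $\cO^s$ is open and dense in $C^s(\tor^d)$ and contains $W_s$. If $W\in\cO^s$, $\delta\ne0$ and $V\in C^{s'}$ with $s'>s$, then $V+\delta W\in\cO^s$.
\end{lemma}

\begin{proof}
By Taylor's theorem, the left side of \eqref{rough} is at most $C\|W\|_{C^s}\rho^s$, and it is $o(\rho^s)$ for a function in $C^{s'}$. This gives openness. It also gives the last assertion, since \eqref{rough} need only be checked on small cubes.

For density, take $\phi\in C_c^\infty((0,1)^d)$ with $\int\phi^2=1$, orthogonal to the polynomials of degree at most $q$. Let $b$ be a large integer. For a $b$-adic cube $Q$ of side $b^{-j}$, let $\phi_Q$ be the copy of $\phi$ rescaled to $Q$, and put $c_Q(f)=b^{js}|Q|^{-1}\int f\phi_Q$. Given $V\in C^s$, choose signs $\sigma_Q=\pm1$ with $\sigma_Qc_Q(V)\ge0$, and set
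$$W=\sum_{j\ge0}u_j,\qquad u_j=b^{-js}\sum_{|Q|=b^{-jd}}\sigma_Q\phi_Q .$$
We have $\|D^ku_j\|_\infty\le Cb^{j(k-s)}$ for $k\le q+1$, so $W\in C^s$. For $Q$ of side $b^{-j}$ we have $c_Q(u_j)=\sigma_Q$ and
$$|c_Q(u_i)|\le Cb^{-(i-j)s}\quad(i>j),\qquad |c_Q(u_i)|\le Cb^{-(j-i)(q+1-s)}\quad(i<j).$$
Hence $|c_Q(V+tW)|\ge t/2$ for all $t>0$, if $b$ is large. Since $c_Q$ annihilates polynomials of degree at most $q$, we get $V+tW\in\cO^s$.

For $W_s$ we may assume $d=1$. Take a Schwartz function $\psi$ with $\hat\psi$ supported in $(1/2,2)$ and $\hat\psi(1)=1$. Let $u(y)$ be $2^{js}W_s(x_0+2^{-j}y)$ minus its Taylor polynomial of degree $q$ at $0$. Then $|u(y)|\le C|y|^s$, and $|\int(u-p)\psi|=1/2$ for every polynomial $p$. Suppose that $\deg p\le q$ and $|u-p|\le\vartheta\le1$ on $[-R,R]$, where $R\ge1$. Then $|p(y)|\le C(1+|y|)^q$, so $1/2\le C\vartheta+C/R$. For a fixed large $R$ this bounds $\vartheta$ from below, uniformly in $x_0$ and $j$.
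\end{proof}

\begin{lemma}\label{distr}
If $V\in\cO^s$, there are $C$ and $\alpha\in(0,1]$ such that $\mes\{x:|V(x)-E|\le t\}\le Ct^\alpha$ for all $E$ and all $t>0$.
\end{lemma}

\begin{proof}
Let $Q$ have side $\rho\le1$, and put $m=\sup_Q|V-E|\ge\mu\rho^s$. The Taylor polynomial of $V-E$ is bounded by $Cm$ on $Q$. Applying Markov's inequality to it, and the H\"older bound to the remainder, gives
$$|V(x)-V(y)|\le Cm(|x-y|/\rho)^{\min(s,1)},\qquad x,y\in Q.$$
So there is an integer $b$, independent of $Q$ and $E$, such that $|V-E|\ge\mu\rho^s/2$ on one of the $b^d$ equal subcubes of $Q$. Iterating, we get $\mes\{|V-E|<\mu b^{-js}/2\}\le(1-b^{-d})^j$.
\end{proof}

To treat both theorems at once we introduce an amplitude.

\definition Let $0<\delta\le1$ and $\rho_\delta=\delta^{2/(q+1-s)}$. We write $U\in\cR(\mu,\delta)$ if, on every cube $Q$ of side $\rho\le\rho_\delta$,
\begin{equation}\label{class}
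\inf_{\deg p\le q}\sup_Q|U-p|\ge\mu\delta\rho^s,\qquad |D^qU(x)-D^qU(y)|\le\mu^{-1}\delta|x-y|^{s-q}\quad(x,y\in Q).
\end{equation}

Every $W\in\cO^s$ lies in some $\cR(\mu,1)$. If $V_0$ is smooth and $\delta\ne0$ is small, then $V_0+\delta W\in\cR(\mu',|\delta|)$ with $\mu'$ independent of $\delta$. Indeed, $\rho^{q+1}\le\delta^2\rho^s$ for $\rho\le\rho_{|\delta|}$.

Put $\Delta_hU(x)=U(x+h)-U(x)$, and fix
$$r=\lceil3s\rceil+1 .$$

\begin{lemma}\label{diff}
Let $U\in\cR(\mu,\delta)$ and $\vr\le\rho_\delta/(4r)$. Then $|\Delta_h^jU|\le C\delta\vr^s$ for $|h|\le\vr$ and $q<j\le r$. Moreover, for every $x$, the average of $|\Delta_h^rU(x+y)|^2$ over $|y|,|h|\le\vr$ is at least $c\,(\delta\vr^s)^2$. Here $C$ and $c>0$ depend only on $d,s,\mu$.
\end{lemma}

\begin{proof}
The upper bound follows from Taylor's theorem. For the lower bound, consider the functions $U(x+\vr\,\cdot)/(\delta\vr^s)$ minus their Taylor polynomials of degree $q$ at $0$. They are bounded and equicontinuous on $[-2r,2r]^d$. If the bound failed, some limit $u$ of such functions would satisfy $\Delta_h^ru(y)=0$ for $|y|,|h|\le1$. Mollifying, we see that $u$ is a polynomial near $0$. But $u$ inherits \eqref{rough} on small cubes, which is impossible for a smooth function.
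\end{proof}

\section{Splitting of a cluster at one scale}\label{sec3}
Let $i$ run over a set of at most $N$ sites. Let $\ell_i:\IR^D\to\IR^d$, $D\le3d$, be linear maps with integer coefficients and norm at most $N$. We assume that there are linear maps $w_0,w_{ij}:\IR^d\to\IR^D$, of norm at most $N$, such that
\begin{equation}\label{indep}
\ell_iw_0=\mathrm{Id}\quad\text{for all }i,\qquad \ell_iw_{ij}=0,\quad\ell_jw_{ij}=\mathrm{Id}\quad\text{for }i\ne j .
\end{equation}
For $z=(x,\w)$ and $\ell_nz=x+n\w$, take $w_0h=(h,0)$ and $w_{ij}h=(-ih,h)/(j-i)$. Condition \eqref{indep} also holds for $z=(x,x',\w)$ and the two families $x+n\w$, $x'+n\w$ taken together. To move one family while fixing the other, shift $x$ or $x'$ alone.

Let $T$ be any real symmetric matrix and let $U\in\cR(\mu,\delta)$. We study
$$H(z)=T+\diag\bigl(U(\ell_iz)\bigr),$$
with eigenvalues $E_1(z)\le E_2(z)\le\dots$. In the lemmas of this section and in the proof in the next one, we divide $H$ by $\delta$. Thus \eqref{class} holds with amplitude $1$ on cubes of side at most $\rho_\delta$.

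In Part I, $X\lesssim Y$ and $X=O_*(Y)$ both mean $|X|\le N^CY$ with $C=C(d,s,\mu)$. We put
$$\theta=N^{-K},$$
where $K$ is a large constant and $N\ge N_0(K)$. The exponents hidden in $\lesssim$ never depend on $K$.

Fix a cube $Q\subset\IR^D$ of side $\rho\le\rho_\delta/(4N)$. Replace each $U(\ell_iz)$ by its Taylor polynomial of degree $q$ at the centre of $Q$. This gives
\begin{equation}\label{taylor}
H(z)=H^0(z)+\diag(R_i(z)),\qquad R_i(z)\lesssim\rho^s\quad\text{if }\dist(z,Q)\le\rho .
\end{equation}
Let $E^0_a(z)$ be the eigenvalues of $H^0(z)$. Call $F:\IR^D\to\IR$ \emph{tame} if $F\lesssim1$ and
$$F(z)=(p_1/p_2)\bigl(z,E^0_a(z),E^0_{a'}(z)\bigr)$$
for some $a,a'$, where $p_1,p_2$ are polynomials of degree $\lesssim1$ and $p_2>0$ at all real arguments. In this section $\IE$ denotes the average over $z\in Q$.

\begin{lemma}\label{tame}
Let $F$ be tame and let $|w|\lesssim\theta^2\rho$. Outside a subset of $Q$ of relative measure $\lesssim\theta$,
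$$\Delta_w^jF(z)\lesssim\bigl(|w|/(\theta\rho)\bigr)^j,\qquad1\le j\le r .$$
In particular, $\IE|F(z+w)-F(z)|\lesssim\theta$.
\end{lemma}

\begin{proof}
Restrict to a line $z=z(t)$ parallel to $w$. Let $\Psi(t,y)$ be the product of $(yp_2-p_1)(z,E^0_b,E^0_{b'})$ over all pairs $b,b'$. It is symmetric in the eigenvalues, so it is a polynomial of degree $\lesssim1$. Its leading coefficient in $y$ is positive, and $\Psi(t,F(z(t)))=0$. Apply Lemma \ref{alg} with radius $\theta\rho$, and integrate over the lines which meet $Q$.
\end{proof}

\begin{lemma}\label{split}
Let $\cC$ be a set of $m\ge2$ consecutive indices, and let $m\le k\le16N$. Let $\cG$ be the set of $z\in Q$ at which
\begin{enumerate}
\item[(i)] the eigenvalues $E_a(z)$, $a\in\cC$, differ by at most $\theta^r\rho^s$;
\item[(ii)] all other eigenvalues are at distance at least $\theta^{-3r}\rho^s$ from them;
\item[(iii)] their spectral projection $P(z)$ satisfies $\sum_iP(i,i)^2\ge m^2/k$.
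\end{enumerate}
Then $\mes\cG\le(1-cm/k)\mes Q$, where $c=c(d,s,\mu)>0$.
\end{lemma}

\begin{proof}
Put $p=1-\mes\cG/\mes Q$. We may assume $p\le1/2$.

\emph{Step 1: a linear relation on $\cG$.} Fix $a\in\cC$, and put
$$Z=H-E_a,\qquad Z_0=H^0-E^0_a,\qquad\tau=\theta^{-r}\rho^s,\qquad\pi(t)=\frac{\tau^2}{t^2+\tau^2},$$
and $P_1=\pi(Z)$, $P_0=\pi(Z_0)$. By \eqref{taylor} and Weyl's inequality, $Z=Z_0+\diag(R_i)-\xi$ with a scalar $\xi\lesssim\rho^s$. We have $\pi(t)=\tau\,\mathrm{Im}\,(t-\sqrt{-1}\,\tau)^{-1}$ and $t\pi(t)=\tau^2\,\mathrm{Re}\,(t-\sqrt{-1}\,\tau)^{-1}$. So the resolvent identity gives
\begin{equation}\label{res}
\|P_1-P_0\|\lesssim\theta^r,\qquad\|ZP_1-Z_0P_0\|\lesssim\rho^s .
\end{equation}
On $\cG$, conditions (i) and (ii) give
\begin{equation}\label{proj}
\|P_1-P\|\le\theta^{4r},\qquad\|ZP_1\|\le\theta^r\rho^s .
\end{equation}
Hence $\|ZP_0\|\lesssim\rho^s$ on $\cG$, and
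$$\|P_0ZP_0\|\le\|P_1Z\|+\|P_0-P_1\|\,\|ZP_0\|\lesssim\theta^r\rho^s .$$
To remove $\xi$, we introduce the linear map
$$\cT(X)=P_0XP_0-m^{-1}\tr(P_0XP_0)\,P_0^2 .$$
On $\cG$ we have $\tr P_0^2=m+O_*(\theta^r)$, so $\|\cT(\mathrm{Id})\|\lesssim\theta^r$. Let $\Pi_i=\cT(e_ie_i^{\mathsf T})$, where $e_i$ is the unit vector at site $i$. We conclude that
\begin{equation}\label{rel}
\Phi(z):=\cT(Z_0)+\sum_iR_i\Pi_i\quad\text{satisfies}\quad\|\Phi(z)\|\lesssim\theta^r\rho^s\ \text{ on }\cG .
\end{equation}
The entries of $\Pi_i$ and of $\tau^{-1}\cT(Z_0)$ are tame.

\emph{Step 2: an upper bound.} Put $\vr=\theta^3\rho$. For $|h|\le\vr$, let
$$g_i(z,h)=\vr^{-s}\Delta_h^rU(\ell_iz).$$
By Lemma \ref{diff}, $|g_i|\le C$. With $w=w_0h$, the Leibniz rule for differences reads
$$\Delta_w^r\Phi=\vr^s\sum_ig_i\Pi_i+\Delta_w^r\cT(Z_0)+\sum_{j<r}\binom rj\sum_i\Delta_w^jR_i\bigl(\cdot+(r-j)w\bigr)\,\Delta_w^{r-j}\Pi_i .$$
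By Lemma \ref{tame}, the following hold outside a set of relative measure $\lesssim\theta$.
\begin{itemize}
\item The term $\Delta_w^r\cT(Z_0)$ is $\lesssim\tau\theta^{2r}=\theta^r\rho^s$.
\item The terms with $j\le q$ are $\lesssim\rho^s\theta^{2(r-q)}\le\theta^r\rho^s$.
\item The terms with $q<j<r$ are $\lesssim\vr^s\theta^2$, because $\Delta_w^jR_i=\Delta_h^jU(\ell_i\cdot)$ for such $j$.
\end{itemize}
Since $r\ge3s+1$, we have $\theta^r\rho^s\le\theta\vr^s$. The points $z,z+w,\dots,z+rw$ all lie in $\cG$, except for a fraction $(r+1)p+O_*(\theta)$ of $z\in Q$. So \eqref{rel} gives
\begin{equation}\label{small}
\Bigl\|\sum_ig_i\Pi_i\Bigr\|\lesssim\theta\qquad\text{outside relative measure }(r+1)p+O_*(\theta).
\end{equation}

Put $t_0=\tr P_0$ and $u=(1+t_0/m)^{-3}$. Since $0\le P_0\le1$, the Hilbert--Schmidt norm satisfies
$$u\,\|\cT(X)\|_{HS}^2\le u\,t_0(1+t_0/m)^2\|X\|^2\le m\|X\|^2$$
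at every $z$. The functions $F_{ij}=u\langle\Pi_i,\Pi_j\rangle_{HS}$ are tame. Let $\IE_h$ denote the average over $|h|\le\vr$, and set
$$I=\IE_h\IE\;u\Bigl\|\sum_ig_i\Pi_i\Bigr\|_{HS}^2=\sum_{i,j}\IE_h\IE\,F_{ij}g_ig_j .$$
The last bound, with $X=\diag(g_i)$, and \eqref{small} give
\begin{equation}\label{upper}
I\le Cmp+O_*(\theta).
\end{equation}

\emph{Step 3: a lower bound.} Let $|v|\lesssim\theta^2\rho$. A shift by $v$ moves a fraction $\lesssim\theta^2$ of $Q$ out of $Q$. Together with Lemma \ref{tame}, this gives
\begin{equation}\label{shift}
\IE\,F_{ij}(z)\,(g_ig_j)(z,h)=\IE\,F_{ij}(z)\,(g_ig_j)(z+v,h)+O_*(\theta).
\end{equation}
For $i\ne j$, take $v=nw_{ij}h$ with $0\le n<n_0=\lceil1/\theta\rceil$. This shift fixes $g_i$, and the average of $g_j$ over $n$ telescopes:
$$\frac1{n_0}\sum_ng_j(z+nw_{ij}h,h)=\frac{\Delta_h^{r-1}U(\ell_jz+n_0h)-\Delta_h^{r-1}U(\ell_jz)}{n_0\vr^s}=O(\theta).$$
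So the terms with $i\ne j$ contribute $O_*(\theta)$ to $I$.

For $i=j$, take $v=w_0y$ in \eqref{shift} and average over $|y|\le\vr$. Since $F_{ii}\ge0$, Lemma \ref{diff} gives
$$I\ge c\,\IE\sum_iF_{ii}-O_*(\theta).$$
On $\cG$, by \eqref{res} and \eqref{proj}, we have $u=1/8+O_*(\theta)$ and $\|\Pi_i\|_{HS}^2=(1-1/m)P(i,i)^2+O_*(\theta)$. By (iii) and $p\le1/2$, it follows that $I\ge cm^2/k-O_*(\theta)$.

Now $m^2/k\ge1/(4N)$, so the errors are negligible for large $K$. Comparison with \eqref{upper} gives $p\ge cm/k$.
\end{proof}

\section{Separation of eigenvalues}
We keep the setting of Section \ref{sec3}. We say that $H(z)$ is \emph{$\kappa$-concentrated at $E_a$} if there is a set $X$ of at most $\kappa$ sites such that $\sum_{i\in X}\psi(i)^2\ge1/2$ for every normalized eigenvector $\psi$ with eigenvalue within $1/N$ of $E_a(z)$.

\begin{theorem}\label{sep}
Given $A>0$, there are $C_2$ and $N_0$, depending only on $A,d,s,\mu$, with the following property. For $N\ge N_0$ there is a set of measure at most $N^{-A}$ in $\tor^D$ outside which, for all $a$ and all integers $\kappa\ge1$,
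$$H(z)\text{ is $\kappa$-concentrated at }E_a\quad\Longrightarrow\quad E_{a+1}(z)-E_a(z)\ge\delta^{C_2}\exp(-C_2\kappa\log^2N).$$
\end{theorem}

\begin{proof}
Fix $a$ and $\kappa\le N$, and divide $H$ by $\delta$. This only shrinks the energy window in the definition of concentration. Regard $\tor^D$ as a probability space.

Let $b$ be the least integer with $b\ge\theta^{-2}$ and $b^{-s}\le\theta^{5r}$. Put
$$\rho_j=b^{-j}/\lceil1/\rho_\delta\rceil,\qquad\Gamma_j=\theta^{-3r}\rho_j^s,$$
and let $\cF_j$ be the partition of $\tor^D$ into cubes of side $\rho_j$. We only use $1\le j\le N^2$. We have
\begin{equation}\label{gam}
2N\Gamma_{j+1}\le\theta^r\rho_j^s,\qquad2N\Gamma_1\le1/N .
\end{equation}

\emph{Step 1: clusters which are constant on cubes.} Let $\pi_j$ be the function $\pi$ of Lemma \ref{split} for $\rho=\rho_j$. Define
$$\phi_{j,l}=\frac{(E_{l+1}-E_l)^2}{(E_{l+1}-E_l)^2+\Gamma_j^2},\qquad\chi_j=\sum_i\bigl[\pi_j(H-E_a)\bigr](i,i)^2 .$$
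On each cube of $\cF_j$, these functions are within $O_*(\theta)$ of tame ones, by \eqref{taylor} and \eqref{res}. Let $\bar\phi_{j,l}$ and $\bar\chi_j$ be their conditional expectations with respect to $\cF_{j+1}$. As $\rho_{j+1}\le\theta^2\rho_j$, Lemma \ref{tame} shows that $\phi_{j,l}-\bar\phi_{j,l}$ and $\chi_j-\bar\chi_j$ have $L^1$ norm $\lesssim\theta$. Let $Y$ be the event that all these differences are at most $1/(10N)$ in modulus. Then $\IP(Y^c)\lesssim\theta$.

Call $l$ and $l+1$ \emph{linked} at level $j$ if $\bar\phi_{j,l}\le0.65$. Let $\cC_j$ be the maximal linked interval of indices containing $a$. It is $\cF_{j+1}$-measurable. On $Y$, a linked gap is at most $2\Gamma_j$ and an unlinked gap exceeds $\Gamma_j$. In particular, $\cC_{j+1}\subset\cC_j$ on $Y$.

\emph{Step 2: the probability of not splitting.} For even $j$, put $m_j=\#\cC_{j-1}$ and
$$S_j=\{\cC_{j+1}=\cC_{j-1},\ \bar\chi_j\ge m_j^2/(8\kappa)\}.$$
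Then $m_j$ is $\cF_j$-measurable and $S_j$ is $\cF_{j+2}$-measurable. Call a cube of $\cF_j$ \emph{active} if $2\le m_j\le2\kappa$ and $\IP(Y^c\mid\cF_j)\le N^{-2}$ on it.

Consider an active cube and a point of $S_j\cap Y$ in it. By \eqref{gam}, the cluster $\cC_{j-1}$ satisfies (i) and (ii) of Lemma \ref{split} with $\rho=\rho_j$. By \eqref{proj}, it satisfies (iii) with $k=16\kappa$. Therefore, with some $c>0$,
$$\IP(S_j^c\mid\cF_j)\ge cm_j/\kappa\qquad\text{on active cubes}.$$
Define
$$\Theta_j=e^{c/\kappa}\bigl(1-m_j^{-1}\mathbf 1_{S_j^c}\bigr)\ \text{ on active cubes},\qquad\Theta_j=1\ \text{ elsewhere}.$$
The conditional expectation of $\Theta_j$ with respect to $\cF_j$ is at most $e^{c/\kappa}(1-c/\kappa)\le1$ on active cubes. Hence
\begin{equation}\label{mart}
\int\Theta_2\Theta_4\cdots\Theta_{2J}\,dz\le1,\qquad\text{where we take }J=\lceil c^{-1}(A+4)\kappa\log N\rceil .
\end{equation}

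\emph{Step 3: conclusion.} Let $Y'\subset Y$ be the set on which also $\IP(Y^c\mid\cF_j)\le N^{-2}$ for all $j$. Its complement has measure $\lesssim\theta$. Suppose that $z\in Y'$, that $H(z)$ is $\kappa$-concentrated at $E_a$, and that $E_{a+1}-E_a<\Gamma_{2J+1}$. Then $a,a+1\in\cC_j$ for all $j\le2J+1$.

By \eqref{gam}, all eigenvalues in these clusters lie within $1/N$ of $E_a$. So the projection $P$ of a cluster of size $m$ has $\sum_{i\in X}P(i,i)\ge m/2$. This gives $m\le2\kappa$ and $\sum_iP(i,i)^2\ge m^2/(4\kappa)$. Thus the cubes containing $z$ are active for $j=2,4,\dots,2J$. Also, by \eqref{proj}, $z\in S_j$ whenever $\cC_{j+1}=\cC_{j-1}$.

So $S_j$ fails only when the cluster shrinks, and this happens at most once for each value of $m_j$. Hence
$$\Theta_2\Theta_4\cdots\Theta_{2J}\ge e^{cJ/\kappa}\prod_{m=2}^N\Bigl(1-\frac1m\Bigr)\ge N^{A+3}.$$
By \eqref{mart}, such $z$ have measure at most $N^{-A-3}$. Choose $K$ so large that the complement of $Y'$ has measure at most $N^{-A-3}$, and sum over $a$ and $\kappa$. Finally, $\log b\le C\log N$, so $\delta\Gamma_{2J+1}\ge\delta^{C_2}\exp(-C_2\kappa\log^2N)$.
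\end{proof}

Proposition \ref{pr3} is the case $\ell_nz=x+n\w$, $\delta=1$, with $N+1$ in place of $N$.

\part{}
\section{Resonant sites}
In Sections 5 and 6 we fix constants $A\ge10$, $B\ge1$, $M_0$ and $\mu$. We consider
$$(H\vp)(n)=-\ve\vp(n+1)-\ve\vp(n-1)+U(x+n\w)\vp(n),$$
where
$$0<\ve\le1,\qquad U\in\cR(\mu,\delta),\qquad\|U\|_{C^s}\le M_0,\qquad|E|\le M_0+3 .$$
No constant will depend on $\ve$ or $\delta$. For an interval $J\subset\IZ$, let $H_J=H_J(x)$ be the restriction of $H$ to $J$, and put $f_J=\det(H_J-E)$ and $G_J=(H_J-E)^{-1}$.

Let $DC(g)$ be the set of $\w$ with $\|k\cdot\w\|\ge g|k|^{-d-1}$ for all $k\in\IZ^d\setminus\{0\}$. Its complement has measure at most $Cg$.

\definition Given $\w$ and $E$, a phase $x$ is \emph{$\ell$-good} if there is an interval $J=[a,b]$ with $0\in J\subset[-\ell,\ell]$ such that
$$\|G_J\|\le e^\ell,\qquad\ve|G_J(0,a)|\le\frac1{8\ell},\qquad\ve|G_J(0,b)|\le\frac1{8\ell}.$$

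The inductive hypothesis at scale $\ell$ is
\begin{enumerate}
\item[h1.] $\mes\{x:x\text{ is not $\ell$-good}\}\le B\ell^{-A}$.
\end{enumerate}

\begin{lemma}\label{sites}
There is $C_1=C_1(A,B,d,s)$ with the following property. Let $N$ be large, let $\w\in DC(N^{-1/4})$, and assume {\rm(h1)} for $\ell\le\log N$. Let $x\in\tor^d$, let $I$ be an interval of $N$ sites, and let $u\ge18$. Then there is $X\subset I$ with
$$2(\#X+\log N)\le C_1N\min(u,\log N)^{-A}$$
such that the following holds for every interval $J\subset I$. Every normalized eigenvector of $H_J(x)$ with eigenvalue within $e^{-u}$ of $E$ has at least half of its mass on $(X\cap J)\cup\partial J$. Here $\partial J$ is a fixed set of at most $\log N$ sites of $J$.

In particular, the number $n(u)$ of eigenvalues of $H_I(x)$ within $e^{-u}$ of $E$ satisfies
\begin{equation}\label{count}
n(u)\le C_1N\min(u,\log N)^{-A}.
\end{equation}
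\end{lemma}

\begin{proof}
Put $\varsigma=N^{-1/(8d+4)}$ and $\ell=\lfloor\min(u/3,c\log N)\rfloor\ge6$. We choose $c=c(d,s)\le1/3$ so small that $|U(y)-U(y')|\le e^{-3\ell}$ whenever $|y-y'|\le\varsigma$ and $N$ is large. Let $S$ be the set of phases at distance at least $\varsigma$ from every $\ell$-good phase, and let $X=\{n\in I:x+n\w\in S\}$.

Mollify the indicator function of the $\varsigma/4$-neighbourhood of $S$ at scale $\varsigma/4$. The result $F$ satisfies $F\ge\mathbf 1_S$ and $\int F\le B\ell^{-A}$, and $\sum_k|k|^{d+1}|\hat F(k)|\le C\varsigma^{-2d-1}$. Summing its Fourier series along the orbit gives
$$\#X\le NB\ell^{-A}+CN^{1/4}\varsigma^{-2d-1}=NB\ell^{-A}+CN^{1/2}.$$
This is the required bound.

Let $\partial J$ consist of the first $\ell$ and the last $\ell$ sites of $J$. Let $\psi$ be an eigenvector as in the statement, extended by zero, and let $n\in J\setminus(X\cup\partial J)$. Take the interval belonging to a good phase within $\varsigma$ of $x+n\w$, and translate it to $[a_n,b_n]\subset J$. Changing the phase and the energy perturbs the matrix by at most $2e^{-3\ell}$. So its inverse changes by at most $4e^{-\ell}\le1/(8\ell)$. Poisson's formula now gives
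$$|\psi(n)|\le\frac1{4\ell}\bigl(|\psi(a_n-1)|+|\psi(b_n+1)|\bigr).$$
Each site appears on the right for at most $2\ell+2$ values of $n$. Squaring and summing, we find that these $n$ carry mass at most $1/2$.

Finally, take $J=I$ and sum over an orthonormal family of eigenvectors. This gives $n(u)/2\le\#X+\log N$.
\end{proof}

\section{Inductive construction using elimination of double resonances}
Let $N_1$ be a large integer with
\begin{equation}\label{delta}
\log(1/\delta)\le(\log N_1)^{A-5}.
\end{equation}
For $N\ge N_1$ we apply Theorem \ref{sep}, with $10N$ in place of $N$ and a sufficiently large exponent, to two kinds of matrices:
\begin{itemize}
\item $H_J(x)\oplus H_{J'}(x)$, where $J,J'\subset[-4N,4N]$ are disjoint intervals, $J'$ may be empty, and $z=(x,\w)$;
\item $H_I(x)\oplus H_I(x')$, where $I\subset[-4N,4N]$ is an interval of $N$ sites and $z=(x,x',\w)$.
\end{itemize}
Let $\cX_N\subset\tor^{2d}$ and $\cX'_N\subset\tor^{3d}$ be the unions of the exceptional sets. We may arrange that each has measure at most $N^{-2A-4}$. Outside them, $\kappa$-concentration implies a gap of at least
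\begin{equation}\label{gap}
\exp\bigl(-C(\log N)^{A-5}-C\kappa\log^2N\bigr).
\end{equation}
Let $\Omega_1$ be the set of $\w\in DC(N_1^{-1/4})$ such that the sections of $\cX_N$ and $\cX'_N$ over $\w$ have measure at most $N^{-2A-2}$ for every $N\ge N_1$. By Chebyshev's inequality,
\begin{equation}\label{omega}
\mes(\tor^d\setminus\Omega_1)\le CN_1^{-1/4}.
\end{equation}
The set $\Omega_1$ does not depend on $E$. From now on $\w\in\Omega_1$.

An interval $I$ of $N$ sites is called \emph{resonant} at $x$ if
$$\dist\bigl(E,\rsp H_I(x)\bigr)\le\exp(-N/\log N).$$

\begin{lemma}\label{double}
Let $N\ge N_1$ and assume {\rm(h1)} for $\ell\le\log N$. Let $I,I'\subset[-4N,4N]$ be intervals of $N$ sites.
\begin{enumerate}
\item[(a)] If $(x,\w)\notin\cX_N$ and $I\cap I'=\emptyset$, then $I$ and $I'$ are not both resonant at $x$.
\item[(b)] $\mes\{x:I\text{ is resonant at }x\}\le N^{-A-1}$.
\end{enumerate}
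\end{lemma}

\begin{proof}
Suppose that both summands of one of the direct sums above are resonant. Then the sum has two consecutive eigenvalues within $\exp(-N/\log N)$ of $E$. By Lemma \ref{sites} with $u=\log N$, it is $\kappa$-concentrated there with $\kappa\le C_1N(\log N)^{-A}$. Outside the exceptional set this contradicts \eqref{gap}.

This proves (a). It also shows that the Cartesian square of the set in (b) lies in the section of $\cX'_N$ over $\w$, which proves (b).
\end{proof}

The second hypothesis describes the spectrum at a fixed resolution.
\begin{enumerate}
\item[h2.] There are numbers $u_0\ge18$, $\eta\ge C_1/u_0$ and $\Lambda\ge\log\ve+10\eta$ such that, for all $x$ and all intervals $J$ with $\#J\ge N_1$,
$$\Bigl|\sum_{E'\in\rsp H_J(x)}\log\max\bigl(|E'-E|,e^{-u_0}\bigr)-\Lambda\,\#J\Bigr|\le\eta\,\#J .$$
\end{enumerate}
From here on, $N_1$ is also large in terms of $\eta$.

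\begin{lemma}\label{det}
Let $N=2n+1$ with $n\ge N_1$. Assume {\rm(h2)}, and {\rm(h1)} for $\ell\le\log N$. Let $(x,\w)\notin\cX_N$, and suppose that $I=[m-n,m+n]\subset[-4N,4N]$ is not resonant at $x$. Then
$$\log|f_I|\ge(\Lambda-2\eta)N,\qquad\ve|G_I(m,m\pm n)|\le e^{-5\eta n}.$$
\end{lemma}

\begin{proof}
The difference between the sum in (h2) and $\log|f_I|$ equals $\int_{u_0}^\infty n(u)\,du$, with $n(u)$ as in Lemma \ref{sites}. Put $u_1=(\log N)^{A-4}$ and $u_2=N/\log N$. As $I$ is not resonant, $n(u)=0$ for $u\ge u_2$. By \eqref{count}, the range $u\le u_1$ contributes at most
$$C_1Nu_0^{1-A}+C_1N(\log N)^{-4}\le\tfrac12\eta N .$$

Let $u_1\le u\le u_2$. Take the set $X$ given by Lemma \ref{sites} for the value $\log N$ of its parameter. Put $\kappa=\lfloor cu/\log^2N\rfloor$ with a small constant $c$, so that $\kappa\ge\log N$. Partition $I$ into at most $\#X/\kappa+1$ intervals $J$, each containing at most $\kappa$ points of $X$.

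Each $H_J$ has at most one eigenvalue within $e^{-u}$ of $E$. Otherwise it would have a gap of at most $2e^{-u}$ at which it is $2\kappa$-concentrated, whereas \eqref{gap} bounds this gap from below by $e^{-u/2}$. Each cut is a perturbation of rank two. By interlacing,
$$n(u)\le5\Bigl(\frac{\#X}{\kappa}+1\Bigr)\le\frac{CN(\log N)^{2-A}}u+5 .$$
So this range contributes at most $CN(\log N)^{3-A}+5N/\log N\le\frac12\eta N$. This proves the first assertion.

By (h2), the determinant of an interval of $n$ sites is at most $e^{(\Lambda+\eta)n}$ in modulus. Cramer's rule then gives
$$\ve|G_I(m,m\pm n)|\le\ve^{n+1}e^{(\Lambda+\eta)n-(\Lambda-2\eta)(2n+1)}\le e^{-(n+1)(\Lambda-\log\ve-5\eta)}\le e^{-5\eta n}.\qedhere$$
\end{proof}

\begin{prop}\label{ind}
Let $N_1$ be sufficiently large in terms of $A,B,M_0,\mu,\eta,d,s$, and assume \eqref{delta}. Let $\w\in\Omega_1$. Suppose that at the energy $E$, {\rm(h2)} holds and {\rm(h1)} holds for $\ell\le3N_1$. Then:
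\begin{enumerate}
\item[(a)] {\rm(h1)} holds for all $\ell$, and the density of states measure $\nu$ of $H$ satisfies $\nu\bigl((E-e^{-u},E+e^{-u})\bigr)\le C_1u^{-A}$ for $u\ge18$.
\item[(b)] $L(U/\ve;\w,E/\ve)\ge\Lambda-\log\ve-2\eta$.
\item[(c)] For all $x$ in a set of full measure which does not depend on $E$, every polynomially bounded solution of $H\vp=E\vp$ decays exponentially.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $\ell>3N_1$, and assume (h1) at all smaller scales. Let $N=2n+1$ be the largest odd integer not exceeding $\ell$. By Lemma \ref{double}(b) and the definition of $\Omega_1$, the interval $[-n,n]$ is not resonant and $(x,\w)\notin\cX_N$, except for a set of $x$ of measure
$$N^{-A-1}+N^{-2A-2}\le\ell^{-A}.$$
All remaining $x$ are $\ell$-good by Lemma \ref{det}. This completes the induction. Letting $N\to\infty$ in \eqref{count} gives the bound on $\nu$.

(b) The number $\ve^{-N}f_{[-n,n]}$ is an entry of the monodromy matrix for the potential $U/\ve$ at energy $E/\ve$. The norm of this matrix is at least $1$ for all $x$. Integrate the first bound of Lemma \ref{det} over the set of $x$ just described, and let $N\to\infty$.

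(c) By the Borel--Cantelli lemma, for almost every $x$ both $(x,\w)$ and $(x+\w,\w)$ lie outside $\cX_N$ for all large $N$. Let $\vp\not\equiv0$ be a polynomially bounded solution. Shifting by one site if necessary, we may assume $\vp(0)\ne0$.

Let $N=2n+1$ be large. If $[-n,n]$ were not resonant, Lemma \ref{det} and Poisson's formula would give $|\vp(0)|\le n^Ce^{-5\eta n}$, which is false. So it is resonant. By Lemma \ref{double}(a), the intervals $[m-n,m+n]$ with $|m|\in\{2n+1,2n+2\}$ are not resonant. Hence $|\vp(m)|\le n^Ce^{-5\eta n}$ for these $m$. Every $m$ with $|m|$ large arises in this way.
\end{proof}

\section{Proof of Main Theorems}

\begin{proof}[Proof of Theorem \ref{th2}]
Take $U=V$, $\ve=1/\lambda$, $\delta=1$, $A=10$ and $N_1=\lfloor\lambda^{\alpha/11}\rfloor$, with $\alpha$ from Lemma \ref{distr}. Here $E$ denotes the energy divided by $\lambda$. Let $|E|\le M_0+3$.

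Using the interval $J=\{0\}$, we see that $x$ is $\ell$-good whenever $|V(x)-E|\ge e^{-\ell}+8\ell\ve$. For $\ell\le3N_1$, the remaining phases have measure at most $C(e^{-\ell}+\ell\ve)^\alpha\le B\ell^{-10}$, with $B$ independent of $\lambda$. This is (h1). For large $\lambda$, hypothesis (h2) holds trivially with
$$u_0=18,\qquad\Lambda=0,\qquad\eta=C_1+18+\log(2M_0+5).$$
So Proposition \ref{ind} applies to every such $E$. We take $\Omega=\Omega_1$, whose measure is controlled by \eqref{omega}. Localization follows from Proposition \ref{ind}(c) and Schnol's theorem.

The Thouless formula reads
$$L(\lambda V;\w,\lambda E)=\log\lambda+\int\log|E'-E|\,d\nu(E').$$
Let $\nu_0$ be the distribution of $V$. Replace the kernel by $\log\max(|E'-E|,t)$, with $t$ small. By Proposition \ref{ind}(a) and Lemma \ref{distr}, this changes its integrals against $\nu$ and $\nu_0$ by at most $C|\log t|^{-9}$, uniformly in $E\in\IR$. In particular, $L$ is continuous in $E$.

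The truncated kernel has Lipschitz constant $1/t$. By Weyl's inequality, its integrals against $\nu$ and $\nu_0$ differ by at most $2\ve/t$. Taking $t=\lambda^{-1/2}$ gives the asymptotic formula. The lower bound follows, since $\int\log|V-E|\,dx\ge-C$ by Lemma \ref{distr}.
\end{proof}

For Theorem \ref{th1} we use the large deviation theorem for analytic potentials; see [BG], [GS] and [Bo, Chapter 5]. It states that there is $\sigma\in(0,1)$ with the following property. For $\w\in DC(g)$, $E$ in a bounded set, and $n$ large in terms of $V_0$, $g$ and that set, the monodromy matrices of $V_0$ satisfy
\begin{equation}\label{ldt}
\mes\bigl\{x:\bigl|n^{-1}\log\|M_{[1,n]}(x,\w,E)\|-L_n\bigr|>n^{-\sigma}\bigr\}\le e^{-n^\sigma}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th1}]
Fix $g$ with $\mes(\tor^d\setminus DC(g))<\gamma/2$. Take $U=V_0+\delta W$ and $\ve=1$. Replacing $W$ by $-W$, we may assume $\delta>0$. For small $\delta$ we have $U\in\cR(\mu,\delta)$ and $\|U\|_{C^s},\|V_0\|_{C^s}\le M_0$, with $\mu$ and $M_0$ independent of $\delta$. Put
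$$\Delta=\log(1/\delta),\qquad N_1=\lceil\exp(\Delta^{\sigma/2})\rceil,\qquad A=10+2/\sigma .$$
Then \eqref{delta} holds. Let $\Omega=\Omega_1\cap DC(g)$. By \eqref{omega}, its complement has measure less than $\gamma$ when $\delta$ is small.

Let $\w\in\Omega$. If $L(V_0;\w,E)<\gamma$, there is nothing to prove. If $|E|>M_0+3$, then $E$ is at distance at least $1$ from both spectra. In that case the Thouless formula and Weyl's inequality show that the two exponents differ by at most $\delta\|W\|_\infty$. So assume
$$|E|\le M_0+3,\qquad L(V_0;\w,E)\ge\gamma .$$
The constants below are uniform in such $\w$ and $E$, and independent of $\delta$.

\emph{Verification of {\rm(h1)}.} First consider the potential $V_0$. The numbers $L_n$ lie in $[\gamma,C]$, and $L_{2n}\le L_n$. By the pigeonhole principle, any $\lceil8C/\gamma\rceil$ consecutive powers of two include an $n$ with $L_n-L_{2n}\le\gamma/8$. So, given a small $c_1>0$ and a large integer $\ell'$, we can choose such an $n$ in $[c_2\ell',c_1\ell']$, where $c_2=c_2(c_1,\gamma)>0$.

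By \eqref{ldt}, outside a set of $x$ of measure $3e^{-n^\sigma}$,
$$\|M_{[-n,n-1]}\|\ge e^{2nL_{2n}-o(n)},\qquad\|M_{[-n,-1]}\|,\ \|M_{[0,n-1]}\|\le e^{nL_n+o(n)}.$$
The largest entry of the first matrix is $\pm f_{[a,b]}$, with $a\in\{-n,-n+1\}$ and $b\in\{n-2,n-1\}$. Up to sign, $f_{[a,-1]}$ and $f_{[1,b]}$ are entries of the other two matrices. Since $L_n-2L_{2n}\le-7\gamma/8$, Cramer's rule gives
$$|G_{[a,b]}(0,a)|,\ |G_{[a,b]}(0,b)|\le e^{-\gamma n/2}.$$
Also $\|G_{[a,b]}\|\le2(2M_0+5)^{2n}\le e^{\ell'/2}$, if $c_1$ is small.

If $\ell'\le\Delta/4$ and $\delta$ is small, then $\|U-V_0\|_\infty\le e^{-3\ell'}$. So for the potential $U$, outside a set of measure $3\exp(-c\ell'^\sigma)$, the same interval satisfies
$$\|G_{[a,b]}\|\le e^{\ell'},\qquad|G_{[a,b]}(0,a)|,\ |G_{[a,b]}(0,b)|\le e^{-c\ell'}.$$
Given $\ell\le3N_1$, take $\ell'=\min(\ell,\lfloor\Delta/4\rfloor)$. Since $\log N_1=o(\Delta^\sigma)$, we have
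$$e^{-c\ell'}\le1/(8\ell),\qquad3\exp(-c\ell'^\sigma)\le\ell^{-A},$$
provided that $\ell$ exceeds a constant and $\delta$ is small. Thus (h1) holds for $\ell\le3N_1$, with $B$ independent of $\delta$.

\emph{Verification of {\rm(h2)}.} Put $\eta=\gamma/10$ and $u_0=18+C_1/\eta$. Let $\nu_{V_0}$ be the density of states measure of $V_0$, and put
$$F(E')=\log\max(|E'-E|,e^{-u_0}),\qquad\Lambda=\int F\,d\nu_{V_0}.$$
By the Thouless formula, $\Lambda\ge L(V_0;\w,E)\ge10\eta$.

Approximate $F$ within $\eta/4$ on $[-M_0-2,M_0+2]$ by a polynomial $p$. Finitely many polynomials suffice for all $E$. For the potential $V_0$, the trace of $p(H_J)$ differs by a bounded amount from the Birkhoff sum over $J$ of $p(H)(0,0)$. This is a smooth function of $(x,\w)$, and its integral in $x$ is $\int p\,d\nu_{V_0}$. Its Birkhoff averages converge uniformly in $x$ and in $\w\in DC(g)$.

Passing from $V_0$ to $U$ changes $\tr F(H_J)$ by at most $e^{u_0}\delta\|W\|_\infty\#J$. Hence (h2) holds when $\delta$ is small.

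Proposition \ref{ind}(b) now gives $L(U;\w,E)\ge\Lambda-2\eta\ge L(V_0;\w,E)-\gamma$. Proposition \ref{ind}(c) and Schnol's theorem give localization. Only $\mu$ and the norm of $W$ were used.
\end{proof}

\appendix
\section{Algebraic Functions}

\begin{lemma}\label{alg}
Let $F:\IR\to[-1,1]$ be continuous, and suppose that $\Psi(t,F(t))\equiv0$ for a non-zero polynomial $\Psi$ of degree at most $m$. Let $\vr>0$. For all $t$ outside a set of measure $Cm^2\vr$, the function $F$ is smooth on $[t-\vr,t+\vr]$, and $|F^{(j)}|\le C_j\vr^{-j}$ there.
\end{lemma}

\begin{proof}
By continuity of $F$, we may assume that $\Psi$ is square-free and has no factor depending on $t$ alone. Choose $y_1\in[2,3]$ and $y_2\in[4,5]$ with $\Psi(\cdot,y_i)\not\equiv0$. Consider the complex zeros of $\Psi(\cdot,y_1)$ and $\Psi(\cdot,y_2)$, and those of the leading coefficient and the discriminant of $\Psi$ in $y$. There are at most $Cm^2$ of them.

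If the disc of radius $4\vr$ about $t$ contains none of these points, then $F$ extends to a holomorphic function on the disc which omits $y_1$ and $y_2$. By Schottky's theorem, the extension is bounded by an absolute constant on the disc of radius $2\vr$. Cauchy's estimates finish the proof.
\end{proof}

\section{Facts on the difference Schr\"odinger equation}
The following facts are standard; see [CL] and [Bo]. The notation is that of Part II.

\emph{Weyl's inequality and interlacing.} The ordered eigenvalues of symmetric matrices $H$ and $H'$ differ by at most $\|H-H'\|$. If $H-H'$ has rank $k$, the numbers of their eigenvalues in any interval differ by at most $2k$.

\emph{Monodromy matrix.} For $\ve=1$, the entries of $M_{[a,b]}$ are $f_{[a,b]}$, $-f_{[a+1,b]}$, $f_{[a,b-1]}$ and $-f_{[a+1,b-1]}$.

\emph{Cramer's rule.} For $a\le i\le j\le b$,
$$|G_{[a,b]}(i,j)|=\ve^{j-i}\,|f_{[a,i-1]}f_{[j+1,b]}|\,/\,|f_{[a,b]}| ,$$
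where the determinant of an empty interval is $1$.

\emph{Poisson's formula.} If $H\vp=E\vp$ on $[a,b]$ and $E\notin\rsp H_{[a,b]}$, then for $a\le n\le b$,
$$\vp(n)=\ve\,G_{[a,b]}(n,a)\vp(a-1)+\ve\,G_{[a,b]}(n,b)\vp(b+1).$$

\emph{Thouless formula.} For rationally independent $\w$, the normalized eigenvalue counting measures of $H_{[1,N]}$ converge weakly to the density of states measure $\nu$, and
$$L(U/\ve;\w,E/\ve)=\int\log|E'-E|\,d\nu(E')-\log\ve .$$

\emph{Schnol's theorem.} For almost every $E$ with respect to the spectral measures, the equation $H\vp=E\vp$ has a non-zero polynomially bounded solution.

\end{document}
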